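\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\F}{\mathbb F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\Rp}{\mathcal R_+}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\ev}{\operatorname{ev}}

\begin{document}

\title[An insertion algorithm for quantum Pieri products]
{An insertion algorithm for Pieri products in the equivariant quantum
$K$-theory of orthogonal and symplectic flag varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X=G/P$ be any flag variety of type $B$, $C$ or $D$. We construct an
insertion algorithm which multiplies an arbitrary Schubert class by an
arbitrary special Schubert class in the torus-equivariant quantum $K$-theory
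of $X$. Up to the expected sign, it writes each coefficient as a sum of
explicit positive terms.
\end{abstract}

\maketitle

\section{Introduction.}

Quantum $K$-theory was defined by Givental \cite{Gi} and Lee \cite{Lee}. For
a flag variety $X=G/P$, the equivariant ring $QK_T(X)$ has a basis of
Schubert classes $\cO^u$. Its structure constants determine those of
cohomology, quantum cohomology and $K$-theory.

Let $\Omega\subset X$ be a special Schubert variety of codimension $p$, that
is, the locus where one tautological subspace meets a fixed subspace. The
Pieri coefficients are defined by
$$
\cO^u\star[\cO_\Omega]=\sum_{w,d}c_u^{w,d}\,q^d\,\cO^w .
$$
Put $\delta=\ell(w)+\deg q^d-\ell(u)$. Following the sign pattern of
\cite{AGM}, we call a rule \emph{positive} if it writes
$(-1)^{\delta-p}c_u^{w,d}$ as a sum of products of factors $e^{-\gamma}$ and
$e^{-\gamma}-1$, where each $\gamma$ is a sum of simple roots.

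In type $A$ such rules are known. Sottile's formula \cite{So} was extended to
quantum $K$-theory by Naito and Sagaki \cite{NS}. Equivariant versions were
recently obtained by Naito, Nguyen Duc and Sagaki \cite{NNS} and by Fan, Guo,
Li and Xiong \cite{FGLX}.

In types $B$, $C$, $D$ the published rules that we know of restrict either
$X$ or $\Omega$. Divisors on $G/B$ are treated in \cite{LNS}. Bergeron and
Sottile \cite{BS} multiply in the cohomology of $G/B$ by classes from a
maximal isotropic Grassmannian. For those Grassmannians there are
non-equivariant rules in $K$-theory \cite{BR} and quantum $K$-theory
\cite{BCP}. For the other isotropic Grassmannians there are rules in ordinary,
quantum and equivariant cohomology \cite{PR,BKT,LR}. Ravikumar \cite{Ra}
expressed their $K$-theoretic Pieri coefficients as alternating sums and
raised the problem of finding a positive formula.

Here we give a positive rule in $QK_T(G/P)$ for all three types, all $P$ and
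all special classes. The orthogonal case has two additional difficulties. In
type $B$ double covers appear and have to be carried through the computation.
In type $D$ some terms have the wrong sign and have to be matched with
others.

The method resembles Kogan's insertion algorithm for rc-graphs \cite{Ko}. He
works with subwords of one long reduced word. Crossings are inserted where two
strands have not met, the history is a chain in Bruhat order, and the partial
result is rectified as more of the word is read. We work with
words in the affine Weyl group. The object carried along is a subset together
with a set partition. It lists the equations of the variety swept out by the
tautological subspaces.

We borrow several ideas. Reading Pieri coefficients from such a variety,
and describing its quadrics by cuts, is the method of \cite{BKT,BR,Ra}.
Breaking the quadrics into coordinate subspaces is used in \cite{LR}. Our
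parametrization of spaces of curves is modelled on that of Richardson
varieties by Marsh and Rietsch \cite{MR}. The action of the affine Weyl group
on quantum Schubert classes goes back to Peterson; see \cite{LS,ISN}.

Section \ref{defs} fixes notation and states Theorems \ref{formula},
\ref{positive} and \ref{ordinary}. Section \ref{alg} describes the algorithm.
Theorem \ref{formula} is proved in Section \ref{proof1}, and the other two in
Section \ref{proof2}. The examples of Section \ref{examples} may be consulted
while reading the algorithm.

\section{Notation, Definitions and Main Results.}\label{defs}

\subsection{Flag varieties}
Let $V=\C^N$ have basis $e_a$ and coordinates $v_a$. Here $N=2n+1$ in type
$B_n$ and $N=2n$ in types $C_n$, $D_n$, with $n\ge2$ ($n\ge3$ in type $D$).
Put $\bar a=N+1-a$, $n'=\lceil N/2\rceil$ and $[r]=\{1,\dots,r\}$. In type $B$
the middle index $n+1$ is denoted by $o$. Set
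$$
z_i=v_iv_{\bar\imath}\quad(1\le i\le n'),\qquad
\rho_c=z_{c+1}+\dots+z_{n'}\quad(0\le c\le n').
$$
Let $G$ be the spin group of the quadratic form $\rho_0$, or the symplectic
group of $\sum_{i\le n} v_i\wedge v_{\bar\imath}$. Its subgroups $T$, $B$,
$B^-$ act by diagonal, upper triangular and lower triangular matrices. Fix a
proper parabolic subgroup $P\supset B$ and put $X=G/P$. We identify $W/W_P$
with its minimal representatives. Let $\cO^w$ and $\cO_w$ be the classes of
the closures of $B^-wP/P$ and $BwP/P$.

Let $t_a$ be the character of $T$ on $e_a$, so that $t_{\bar a}=t_a^{-1}$. Let
$\Rp$ be the set of polynomials in $e^{-\alpha_1}-1,\dots,e^{-\alpha_n}-1$
with nonnegative integer coefficients. A \emph{good ratio} is a character
$t=t_s/t_a$ with $a\le s$, where $(a,s)\ne(n,n+1)$ in type $D$. It equals
$e^{-\gamma}$ for a sum $\gamma$ of simple roots, so $t$ and $t-1$ lie in
$\Rp$.

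Put $I_d(f,g,g')=\chi_T(\overline M_{0,3}(X,d),\ev_1^*f\cdot\ev_2^*g\cdot
\ev_3^*g')$. The quantum product is characterized by
\begin{equation}\label{QK}
\sum_dq^dI_d(f\star g,1,g')=\sum_dq^dI_d(f,g,g').
\end{equation}

\subsection{Special Schubert varieties}
Let $E=\operatorname{span}(e_a:a\in S_0)$ be a $P$-stable subspace of
dimension $k$. For $r<N$ put $F=\operatorname{span}(e_{r+1},\dots,e_N)$ and
$$
\Omega=\{gP:\ gE\cap F\ne0\}.
$$
There are two families of special Schubert varieties.
\begin{itemize}
\item \emph{Rows.} $E$ is isotropic. In types $B$, $D$, either $F$ is
isotropic or $\rho_0$ has rank at least $3$ on $F$.
\item \emph{Columns.} $E^\perp$ is isotropic. In types $B$, $D$, the form
$\rho_0$ has rank at least $3$ on $E$.
\end{itemize}
Put $\epsilon=1$ for rows of type $B$ or $D$ with $F$ isotropic, and
$\epsilon=0$ otherwise. We assume that $p=r-k+1-\epsilon$ is positive; it is
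the codimension of $\Omega$. The second family of maximal isotropic $F$ in type
$D$ is reduced to this one by exchanging $e_n$ and $e_{n+1}$.

Let $\cE$ be the bundle on $X$ with fibres $gE$. Let $\mathbf P$ be the quadric
$\rho_0=0$ if $\epsilon=1$, and $\PP(V)$ otherwise. For the natural maps
$\pi:\PP(\cE)\to X$ and $\psi:\PP(\cE)\to\mathbf P$ we have
\begin{equation}\label{push}
[\cO_\Omega]=\pi_*\psi^*[\cO_{\PP(F)}].
\end{equation}
For rows this holds because projections between flag varieties pull back and
push forward Schubert structure sheaves to Schubert structure sheaves. For
columns it is pulled back from the ordinary Grassmannian. Indeed, the
determinantal scheme $\Omega$ has the expected codimension, so it is
Cohen--Macaulay. It is reduced because its class $c_p((\cE^\perp)^*)$ is a
single Schubert class.

Write $H=[\cO(-1)]$, $H_a=H/t_a$ and $\br S=\prod_{a\notin S}(1-H_a)$ for
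$S\subset[N]$. For a rational function $f(H)$ set
$$
\Theta(f)=\sum_{s>r}\frac{f(t_s)}{\prod_{s'>r,\ s'\ne s}(1-t_s/t_{s'})}.
$$
If $f$ is a polynomial, this is $\chi_T(\PP(F),f)$.

\subsection{Words and paths}\label{words}
Let $\Lambda$ be the coroot lattice, so that $H_2(X)=\Lambda/\Lambda_P$. Let
$\theta$ be the highest root and put $\alpha_0=-\theta$. The group
$W_{\rm af}=W\ltimes\Lambda$ is generated by
$s_0=\mathsf t_{\theta^\vee}s_\theta$ and $s_1,\dots,s_n$. It acts on
$\cP=W/W_P\times H_2(X)$ by
$$
w'(w,d)=(w'w,d),\qquad \mathsf t_\beta(w,d)=(w,d+w^{-1}\beta).
$$
Fix a dominant $\nu\in\Lambda$ with stabilizer $W_P$. Let $\Psi(w)$ be the set
of roots $\gamma$ with $\br{\gamma,w\nu}>0$. A letter $i\in\{0,\dots,n\}$ is an
\emph{ascent} of $(w,d)$ if $\alpha_i\in\Psi(w)$, and a \emph{descent} if
$-\alpha_i\in\Psi(w)$. Otherwise $s_i$ fixes $(w,d)$.

Put $\ell(w,d)=\ell(w)+\deg q^d$. An ascent raises $\ell$ by one. This is
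clear for $i\ne0$. For $i=0$ the change is
$$
\sum_{\gamma\in\Psi(w)}\bigl([s_\theta\gamma<0]-[\gamma<0]
-\br{\gamma,\theta^\vee}\bigr),
$$
and the only nonzero term is the $1$ coming from $\gamma=-\theta$.

The \emph{roots} of a word $i_1\dots i_L$ are the affine roots
$s_{i_L}\cdots s_{i_{j+1}}\hat\alpha_{i_j}$, where the $\hat\alpha_i$ are the
simple affine roots. The word \emph{ascends} from $(w,d)$ if its letters,
applied from right to left, are successive ascents. This means that the finite
parts of its roots lie in $\Psi(w)$.

From now on fix $u,w,d$. Put $x=(u,0)$ and $y=(w,d)$, so that
$\delta=\ell(y)-\ell(x)$. For $\delta\ge1$ choose a reduced word $Q_0$ of
$\mathsf t_{w\nu}$. The finite parts of its roots are exactly the elements of
$\Psi(w)$. Hence
$$
Q=Q_0^{\delta+1}=i_1\dots i_L
$$
ascends from $y_*=(w,d-(\delta+1)\nu)$ to $y$. If $d=0$ one may instead take
for $Q$ a reduced word of $w$, with $y_*=(\mathrm{id},0)$. Let $w_*$ be the
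first component of $y_*$.

Subwords of $Q$ are regarded as sets of positions. A \emph{path} to $x'\in\cP$
is a subword $K$ which ascends from $y_*$ to $x'$. A position $j\notin K$ is
\emph{free} if $gs_{i_j}>g$ in $W_{\rm af}$, where $g$ is the product of the
letters of $K$ to the left of $j$. Paths take the place of rc-graphs, and a
free position is one where two strands touch without having crossed.

\subsection{Main Results}
For each path to $x$, Section \ref{alg} defines finitely many \emph{runs} of an
insertion algorithm. A run performs some number $m$ of insertions and returns a
polynomial $\Delta(H)$. Its \emph{weight} is
$$
\wt=(-1)^{m-p}\,\Theta\bigl(\Delta/(1-H^2)^\epsilon\bigr).
$$

\begin{theorem}\label{formula}
If $\delta\ge1$, then $(-1)^{\delta-p}c_u^{w,d}$ is the sum of the weights of
all runs.
\end{theorem}

If $\delta\le0$, the coefficient vanishes unless $y=x$. In that case it is the
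restriction of $[\cO_\Omega]$ to the point $u$, for which a positive formula
is known \cite{Wi}.

In type $D$ with $r=n$, certain runs will be called \emph{bad}. In all other
cases there are none.

\begin{theorem}\label{positive}
The weight of a run which is not bad lies in $\Rp$. There is an explicit
injection from bad runs to the other runs, and the weights of a bad run and of
its image, its \emph{partner}, add up to an element of $\Rp$. These elements
are expanded in Section \ref{proof2} as sums of products of factors $t$ and
$t-1$, with $t$ a good ratio.
\end{theorem}

Without the torus the weights take a shorter form. Table \eqref{table} attaches
to each run an expression $Z(h)$. Unless the run is \emph{linear} (Section
\ref{end}), $Z$ is a product of factors $2$, $1+h$ and $2+h$.

\begin{theorem}\label{ordinary}
In non-equivariant quantum $K$-theory, discard the bad runs and their
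partners. A nonlinear run contributes the coefficient of $h^{m-p}$ in $Z(h)$.
A remaining linear run contributes $1$ if $m=p$, except when its final set
$S'$ is isotropic and $|S'\setminus[n]|$ is even. In all other cases it
contributes $0$. For $\delta\ge1$ the contributions add up to
$(-1)^{\delta-p}c_u^{w,d}$.
\end{theorem}

Taking $d=0$ and $P$ maximal answers Ravikumar's question.

\section{Insertion Algorithm}\label{alg}

\subsection{Preliminaries}
For $S\subset[N]$ put $D=D(S)=\{i\le n':\ i,\bar\imath\in S\}$. Call $S$
\emph{isotropic} if $D=\emptyset$. The numbers $0,\dots,n'$ are called
\emph{cuts}. A \emph{state} $\sigma$ consists of a set $S$ and a partition of
the cuts into blocks such that
\begin{equation}\label{state}
\text{$i-1$ and $i$ lie in different blocks if and only if $i\in D$.}
\end{equation}
In type $B$, if $o\in S$, a block containing neither $n$ nor $n+1$ may be
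labelled \emph{doubled} or \emph{odd}. Unlabelled blocks are \emph{plain}. Let
$\mu$ and $\omega$ be the numbers of doubled and odd blocks, and set
$$
\kappa=|D|+1-\#\text{blocks},\qquad
\Gamma=(1-H^2)^\kappa(1+H)^\mu H^\omega,\qquad [\sigma]=\br S\,\Gamma .
$$

Each letter $i$ has two arrows $a\to b$ and $\bar b\to\bar a$, which may
coincide, and a cut $c$:
$$
\begin{array}{c|c|c|c|c|c|c}
i&1\le i<n&n\ (B)&n\ (C)&n\ (D)&0\ (B,D)&0\ (C)\\ \hline
a\to b&i\to i+1&n\to o&n\to\bar n&n-1\to\bar n&\bar2\to1&\bar1\to1\\
c&i&n&n&n-1&1&0
\end{array}
$$
The letter $n$ of type $B$ is called \emph{short}. A letter is \emph{active}
in a state if $a,\bar b\in S$, or if it is short and $a\in S$.

\subsection{Start of the algorithm}
Choose a path $K$ to $x$. Start with $S=w_*(S_0)$ and the finest partition
satisfying \eqref{state}, with all blocks plain. Read $Q$ from right to left.
A position of $K$ causes a rectification, a free position causes an insertion
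step, and the other positions are ignored.

\subsection{Rectifications}
Apply $s_i$ to $S$. That is, exchange $a$ with $b$ and $\bar b$ with $\bar a$;
for the short letter, exchange $n$ with $\bar n$. If this changes $D$, the cut
$c$ lies in the block of exactly one of $c-1$, $c+1$. In that case move it to
the block of the other. Labels stay with their blocks.

\subsection{Insertions}
At a free position, the state $\sigma\leftarrow i$ is defined in two cases.
\begin{itemize}
\item[(I1)] The letter is not active, and one of its arrows starts in $S$ and
ends outside $S$. Add the end of this arrow to $S$.
\item[(I2)] The letter is active, and $c$ is not alone in its block. Add $b$
and $\bar a$ to $S$, and split off $\{c\}$ as a plain block. If the letter is
short and $o$ was already in $S$, the rest of the old block becomes doubled.
Otherwise it keeps its label.
\end{itemize}
In these cases we choose either to \emph{insert}, passing to
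$\sigma\leftarrow i$, or to \emph{skip}, keeping $\sigma$. An insertion raises
$|S|-\kappa$ by one.

If $\{c\}$ is a doubled or odd block, we \emph{twist}: the block becomes, or
remains, odd. In all remaining cases the attempt is abandoned.

\subsection{End of the algorithm}\label{end}
Since $Q$ is reduced, the leftmost position outside $K$ is free. No choice is
made at this last step. If (I1) or (I2) applies, both outcomes are carried
through the remaining rectifications. This gives a skipped state $\sigma$ and
an inserted state $\sigma'$, with sets $S\subset S'$. We put
$\Delta=[\sigma']-[\sigma]$ and count the step as an insertion. If the last
step is a twist, we put $\Delta=[\sigma]$, where $\sigma=\sigma'$ is the final
state.

A \emph{run} is a path with a sequence of choices which is not abandoned. Let
$\Gamma,\kappa,\mu,\omega$ refer to $\sigma$, and put
$Z_0=(2+h)^{\kappa+\mu-\epsilon}(1+h)^\omega$. Subtracting, and using
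$H^2=H_aH_{\bar a}$, gives the middle column below. The last column defines
$Z$.
\begin{equation}\label{table}
\begin{array}{l|l|l}
\text{last step}&\Delta/\Gamma&Z/Z_0\\ \hline
S'=S\sqcup\{b\}&H_b\br{S'}&1\\
S'=S\sqcup\{b\},\text{ doubling}&(H_o+H_b)\br{S'}&2\\
S'=S\sqcup\{b,\bar a\}&H_b\br{S'\setminus\bar a}
 +H_{\bar a}\br{S'\setminus a}&2\\
S'=S&H^2\br S/(1-H^2)&(1+h)/(2+h)\\
S'=S,\text{ doubling}&(H_o+H^2)\br S/(1-H^2)&1\\
\text{twist}&\br S&1/(1+h)
\end{array}
\end{equation}
Here $a,b$ denote the indices after the final rectifications.

A run is \emph{linear} if $\epsilon=1$ and $S$ is isotropic. A linear run is
\emph{bad} if the type is $D$, $r=|S|=n$, and $|S\setminus[n]|$ is even.

\section{Proof of Theorem \ref{formula}.}\label{proof1}

For $x'=(u',d')$ and $y'=(w',d'')$, let $M(x',y')$ be the variety of maps
$f:\PP^1\to X$ of degree $d''-d'$ with $f(0)\in B^-u'P/P$ and
$f(\infty)\in Bw'P/P$. By Kleiman transversality it is open and dense in the
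corresponding Gromov--Witten variety
$\overline M(x',y')\subset\overline M_{0,3}(X,d''-d')$, whose class is
$\ev_1^*\cO^{u'}\cdot\ev_3^*\cO_{w'}$. By \cite[Corollaries 3.1 and 3.3]{BCMP},
this variety is either empty, or irreducible and unirational with rational
singularities. In the second case we write $x'\le y'$, and its dimension is
$\ell(y')-\ell(x')$. This dimension is zero only if $x'=y'$, since nonconstant
maps can be reparametrized.

Let $\zeta$ be the coordinate on $\PP^1$. Let $\xi_i(\tau)$ and $\eta_i(\tau)$
be the root subgroups of $\alpha_i$ and $-\alpha_i$, where for $i=0$ the
parameters are $\tau/\zeta$ and $\tau\zeta$. They generate a group
$G_i\cong SL_2$ in $G(\C[\zeta^{\pm1}])$, which acts on maps $\PP^1\to X$. Let
$B_i\supset\xi_i(\C)$ and $B_i^-\supset\eta_i(\C)$ be its Borel subgroups, and
let $\dot s_i\in G_i$ represent $s_i$.

Put $D_iy'=s_iy'$ if $i$ is an ascent of $y'$, and $D_iy'=y'$ otherwise. For a
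subword $R$ of $Q$, let $y_R$ be obtained from $y_*$ by applying the $D_i$
along $R$ from right to left.

For a state without odd blocks define $J_i\sigma$ as follows. It is
$\sigma\leftarrow i$ in cases (I1) and (I2). If $\{c\}$ is a doubled block, it
is $\sigma$ with this block made plain. Otherwise it is $\sigma$. Set
$$
Y(\sigma)=\{v\in\C^S:\ \rho_c(v)=\rho_{c'}(v)\text{ whenever $c,c'$ lie in one
block}\}.
$$
Let $\tilde Y(\sigma)$ be the cover of $Y(\sigma)$ obtained by adjoining a
square root of $\rho_c$ for each doubled block.

Finally, let $\F\supset\C$ be a field and $v\in\F^N$. We say that $(\F,v)$
\emph{has state $\sigma$} if $v$ is a generic point of $Y(\sigma)$, these
square roots exist in $\F$, and $\F$ is purely transcendental over the field
$\F_0$ which they generate together with $v$.

The theorem will follow from five statements.
\begin{enumerate}
\item (a) Let $x'\le y'$. If $i$ is an ascent of $y'$, then
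$(\tau,f)\mapsto\eta_i(\tau)f$ maps $\C\times M(x',y')$ birationally to
$M(x',s_iy')$. Otherwise $(\tau,f)\mapsto(\tau,\eta_i(\tau)f)$ is a birational
automorphism of $\C\times M(x',y')$. In both cases $D_ix'\le D_iy'$.

\noindent(b) If $x'\le D_iy'$ and $x'\not\le y'$, then $i$ is a descent of
$x'$, and $\dot s_i$ maps $M(s_ix',y')$ birationally to $M(x',s_iy')$.

\item Let $x'$ have effective degree and $\ell(x')\ge\ell(x)$. Then
$x'\le y_R$ if and only if $R$ contains a path to $x'$. In that case there is
a unique such path $K$ for which all of $R\setminus K$ is free. If $x_j,y_j$
are obtained from the positions of $K$ and $R$ to the right of $j$, then
$x_j\le y_j$ for all $j$, and $x_{j-1}\not\le y_j$ for $j\in K$. Moreover,
\begin{equation}\label{euler}
\sum_{R:\ x'\le y_R}(-1)^{L-|R|}=
\begin{cases}1,&x'=y,\\0,&x'\ne y.\end{cases}
\end{equation}

\item $\tilde Y(\sigma)$ is an integral variety of dimension $|S|-\kappa$ with
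rational singularities. The direct image of $\cO_{\PP\tilde Y(\sigma)}$ on
$\PP(V)$ has class $[\sigma]$.

\item If $(\F,v)$ has state $\sigma$, then $(\F(\tau),\eta_i(\tau)v)$, taken
at $\zeta=1$, has state $J_i\sigma$. The same holds for $\xi_i$ with the
arrows reversed.

\item Let $K$ be a path to $x$ and $A$ a set of free positions. Let
$\sigma(K,A)$ be obtained from the initial state by rectifying at $K$ and
applying $J_i$ at $A$. Then
$$
\chi_T\bigl(\overline M(x,y_{K\cup A}),\ev_2^*[\cO_\Omega]\bigr)
=\Theta\bigl([\sigma(K,A)]/(1-H^2)^\epsilon\bigr).
$$
\end{enumerate}

\subsection{Proof of (1)}
The space $\hat X=G/[P,P]$ is a torsor over $X$ under a torus with cocharacter
lattice $H_2(X)$. Every $f$ lifts to a map $\varphi:\C^*\to\hat X$. There is a
unique $d''$ such that $\varphi\zeta^{-d''}$ is regular at $\infty$. Put
$\mathbf y(\varphi)=(w',d'')$, where $f(\infty)\in Bw'P/P$. Define
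$\mathbf x(\varphi)$ in the same way at $0$, using $B^-$. Then $M(x',y')$
consists of the maps having a lift with $\mathbf x=x'$ and $\mathbf y=y'$.

The group $G_i$ changes these positions as follows. Let $i$ be an ascent of
$y'\in\cP$, and let $g$ range over $G_i$.
\begin{itemize}
\item If $\mathbf y(\varphi)\in\{y',s_iy'\}$, then $\mathbf y(g\varphi)=y'$ on
one coset $B_ig_0$, and $\mathbf y(g\varphi)=s_iy'$ off it.
\item If $\mathbf x(\varphi)\in\{y',s_iy'\}$, then $\mathbf x(g\varphi)=s_iy'$
on one coset $B_i^-g_1$, and $\mathbf x(g\varphi)=y'$ off it.
\item A position fixed by $s_i$ is not changed by $G_i$.
\end{itemize}
To see this, let $I=\{g\in G(\C[[\zeta^{-1}]]):g(\infty)\in B\}$. The formal
loops with $\mathbf y=(w',d'')$ form the $I$-orbit of
$\varphi_0=\dot w'\zeta^{d''}$, because $G\to\hat X$ is smooth. Write
$I=I'T\xi_i(\C)$, where $I'$ is the pro-unipotent radical of the $i$th
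parahoric subgroup and is normalized by $G_i$. For an ascent, $\xi_i$ fixes
$\varphi_0$. So the orbit of $y'$ is $I'T\varphi_0$, and that of $s_iy'$ is
$\xi_i(\C)\dot s_iI'T\varphi_0$. The first claim now follows from the Bruhat
decomposition of $G_i$. If $s_i$ fixes the position, then $G_i$ fixes
$\varphi_0$ and preserves its orbit. The argument at $0$ is symmetric.

In particular, $\eta_i(\tau)$ preserves $\mathbf x$. The cosets of $B_i$ are
the distinct $B_i\eta_i(\tau)$ together with $B_i\dot s_i^{-1}$.

(a) If $i$ is an ascent of $y'$, the map is defined and injective on
$\C^*\times M(x',y')$. It is birational because the target is irreducible of
the same dimension. Otherwise, for each $f$, the map $\eta_i(\tau)f$ lies in
$M(x',y')$ for all but at most one $\tau$. Thus $x'\le D_iy'$ in both cases.
If $i$ is an ascent of $x'$, the coset $B_i^-g_1$ is not contained in any
coset of $B_i$. So it contains a $g$ which gives the positions $s_ix'$ and
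$D_iy'$.

(b) Let $\varphi$ have positions $x'$ and $s_iy'$. Since $x'\not\le y'$, the
coset $B_ig_0$ contains no $\eta_i(\tau)$. Hence it contains $\dot s_i^{-1}$.
For the same reason $\mathbf x(\dot s_i^{-1}\varphi)\ne x'$. So
$\dot s_i^{-1}$ injects $M(x',s_iy')$ into $M(s_ix',y')$. Comparing dimensions
shows that $i$ is a descent of $x'$ and that the injection is birational.

\subsection{Proof of (2)}
If $R$ contains a path to $x'$, then $x'\le y_R$ by (1a) and induction.

Conversely, let $x_0=x'\le y_R$, and scan $Q$ from the left. If
$x_{j-1}\le y_j$, put $x_j=x_{j-1}$. Otherwise $j\in R$; we \emph{keep} $j$ and
put $x_j=s_{i_j}x_{j-1}$. By (1b), $x_j\le y_j$ always, and at a kept position
both sequences descend. We claim that $x_L=y_*$, so that the kept positions
form a path $K$.

For the word of $w$ allowed when $d=0$, all degrees are zero and
$x_L\le(\mathrm{id},0)$, which proves the claim. In general,
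$\ell(x_L)\le\ell(y)-L$, so at least $L-\delta$ positions are kept. Hence some
copy of $Q_0$ is kept entirely. An element $(w',d')$ from which $Q_0$ ascends
has $\Psi(w')\supset\Psi(w)$, and so $w'=w$. Along this copy, therefore, $x_j$
and $y_j$ have the same first component, and their degrees differ by a constant
effective class $d_0$.

Suppose $d_0\ne0$. Choose a simple root $\alpha\in\Psi(\mathrm{id})$ with
$d_0-\alpha^\vee$ effective. Some position $j$ of the copy has a root with
finite part $w\alpha$. There $\alpha_{i_j}=w'\alpha$, for a representative $w'$
of the first component of $y_j$.
\begin{itemize}
\item If $i_j\ne0$, the points $s_{i_j}w'$ and $w'$ of $X$ are joined by a
curve of degree $\alpha^\vee$.
\item If $i_j=0$, then $s_\theta w'<w'$ in the Bruhat order on $W/W_P$, and the
degrees of $x_{j-1}$ and $y_j$ differ by $d_0-\alpha^\vee$.
\end{itemize}
In either case, attaching curves of total degree $d_0-\alpha^\vee$ gives
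$x_{j-1}\le y_j$. This is impossible, since $j$ is kept. So $x_j=y_j$ on this
copy. Equality persists to the end of the scan, and the claim follows.

The roots of an ascending word have finite parts in $\Psi(w_*)$. No two of
them are opposite, so the word is reduced. The stabilizer of $y_*$ is generated
by the reflections in the affine roots with finite part outside
$\pm\Psi(w_*)$, and the product of the word inverts none of these roots. Each
coset of a reflection subgroup contains exactly one element with this property
\cite[Corollary 3.4]{Dy}. Also, all reduced words of one element have the same
roots. So the paths to $x'$, if there are any, are exactly the reduced subwords
for one element $g\in W_{\rm af}$.

The complements of the subwords of $Q$ containing a reduced word of $g$ form a
simplicial ball, unless $g$ is the product of $Q$ \cite[Theorem 3.7 and
Corollary 3.8]{KM}. This gives \eqref{euler}.

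A word containing a reduced word of $g$ has exactly one reduced subword for $g$
outside which every position is free (compare \cite[Lemma 3.5]{MR}). Indeed,
the last letter $s$ must be used if and only if $gs<g$, and one continues by
induction. Let $K'$ be this subword of $R$.

The defining property of $K'$ passes to suffixes, and an unused first letter is
always free. By uniqueness, $K'$ uses a position only if the rest of the path
cannot be found in $R$ to the right of it. The same is true of $K$, by the
first sentence of this proof. Induction from the left gives $K=K'$.

\subsection{Proof of (3)}
Introduce a variable $g_\beta$ for each block $\beta$ not containing $n'$. Put
$\hat\rho_c=0$ on the block of $n'$. For $c$ in another block $\beta$, put
$\hat\rho_c=g_\beta^2$ if $\beta$ is doubled or, in type $B$, contains $n$; in
the latter case $g_\beta=v_o$. Otherwise put $\hat\rho_c=g_\beta$. In the
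variables $g_\beta$ and $v_a$ ($a\in S\setminus o$), the scheme $\tilde Y$ is
given by
$$
v_iv_{\bar\imath}=\hat\rho_{i-1}-\hat\rho_i\qquad(i\in D\setminus o).
$$
The right sides are nonzero by \eqref{state}.

Give the variables positive weights so that the initial forms are
$v_iv_{\bar\imath}=\pm g^{\mathbf m_i}$, with monomials $g^{\mathbf m_i}$.
Apart from unused variables, these define the semigroup ring of the lattice
points in the convex cone
$$
\Bigl\{(\mathbf a,\mathbf b):\ \mathbf a\ge\sum_i\max(0,-b_i)\,\mathbf m_i\Bigr\}.
$$
So the initial forms are a regular sequence, and $\tilde Y$ degenerates flatly
to a normal toric variety. Hence $\tilde Y$ is integral of dimension
$|S|-\kappa$. It has rational singularities, since toric varieties do and the
property is stable under deformation \cite{El}.

Thus $Y$ is a complete intersection of $\kappa$ $T$-invariant quadrics in
$\C^S$. The ring of $\tilde Y$ is free over that of $Y$, with basis the
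squarefree products of the square roots. These roots have degree $1$ and weight
$0$, which gives the class $[\sigma]$. In particular, if $(\F,v)$ has state
$\sigma$, then $\F_0$ is the algebraic closure of $\C(v)$ in $\F$, and it has
degree $2^\mu$ over $\C(v)$.

\subsection{Proof of (4)}
Put $v'=\eta_i(\tau)v$. After rescaling $\tau$, we have $v'_b=v_b+\tau v_a$. If
the arrows are distinct, then also $v'_{\bar a}=v_{\bar a}-\tau v_{\bar b}$,
except that $v'_{\bar a}=v_{\bar a}-2\tau v_o-\tau^2v_a$ for the short letter.
The other coordinates do not change.

If the letter is not active, no $z_j$ changes. If it is active, only $\rho_c$
changes. (For the letter $n$ of type $C$ this holds up to a common shift of all
the $\rho$'s, which is irrelevant.) The change is $\pm\tau v_av_{\bar b}$,
except for the short letter, where $\rho_n(v')=(v_o+\tau v_a)^2$. In all cases
$v'$ lies on $Y(J_i\sigma)$.

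Let $\F_0'$ be generated by $v'$ and the square roots required by $J_i\sigma$.
The field $\F(\tau)$ is purely transcendental over $\F_0(\tau)$, which has
transcendence degree $\dim Y(\sigma)+1$. It is therefore enough to show that
$\F_0(\tau)=\F_0'$ in cases (I1) and (I2), and that $\F_0(\tau)$ is generated
over $\F_0'$ by one element otherwise.

In case (I1), $\tau$ is a constant multiple of the ratio of the coordinates of
$v'$ at the two ends of the arrow.

In case (I2), choose $c'\ne c$ in the block of $c$. Then
$\rho_c(v)=\rho_{c'}(v')$, so all the old square roots lie in $\F_0'$. If the
letter is not short,
$$
\tau=\pm\frac{\rho_c(v')-\rho_{c'}(v')}{v'_av'_{\bar b}}.
$$
If it is short, $\tau=(v_o'-v_o)/v_a'$. Here $v_o$ is either zero or the newly
required square root of $\rho_{c'}(v')$.

If $\{c\}$ is a doubled block, with square root $g$ of $\rho_c(v)$, then
$\tau=\pm(\rho_c(v')-g^2)/(v'_av'_{\bar b})$. So $\F_0(\tau)=\F_0'(g)$. In the
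remaining cases $\F_0(\tau)=\F_0'(\tau)$. The proof for $\xi_i$ is the same.

\subsection{Proof of (5)}
Use the notation of (2) for $R=K\cup A$. Let $\cE_j$ be the total space of
$\ev_2^*\cE$ over $\overline M(x_j,y_j)$, where $\ev_2(f)=f(1)$. Start with a
generic vector of $\cE_L=w_*E$. Moving to the left, apply $\dot s_i$ at the
positions of $K$, and $\eta_i$ with a new parameter at the positions of $A$. By
(1) and (2), the pair $(\F,v)$ at each stage consists of the function field of
the product of $\cE_j$ with an affine space, and the tautological vector.

We claim that its state is the one prescribed. At positions of $A$ this is (4).
Consider a position of $K$. The short $\dot s_n$ fixes all $z_j$. In type $C$,
$\dot s_0$ and $\dot s_n$ change the sign of $z_1$ and $z_n$ respectively.
Every other $\dot s_i$ exchanges $z_c$ and $z_{c+1}$. So the rectification rule
is correct if the letter is short, if one of the affected $z_j$ vanishes on
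$Y(\sigma)$, or if $\{c\}$ is a plain block.

No other case occurs. The letter $i$ is a descent of $y_{j-1}$, so by (1a) the
pair $(\F(\tau),\eta_i(\tau)\dot s_iv)$ is isomorphic to
$(\F(\tau),\dot s_iv)$. Equivalently,
$(\F(\tau),\xi_i(\tau)v)\cong(\F(\tau),v)$. In any other case $\xi_i$ would be
active. By (4) it would then raise the transcendence degree of $\C(v)$, or halve
the degree of its algebraic closure in the ambient field. This proves the claim.

Let $\sigma=\sigma(K,A)$. The square roots are rational functions on the normal
variety $\cE_0$ and have regular squares. Hence they are regular, linear on the
fibres and $T$-invariant. They give a surjection
$\PP(\cE_0)\to\PP\tilde Y(\sigma)$, whose general fibre is irreducible and
unirational by the claim. For such a map between projective varieties with
rational singularities, the derived direct image of $\cO$ is $\cO$
\cite[Theorem 7.1]{Kol}. By (3), the direct image of $\cO_{\PP(\cE_0)}$ on
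$\PP(V)$ has class $[\sigma]$.

Now apply \eqref{push}, the projection formula and localization on $\PP(F)$.
If $\epsilon=1$, pushing forward from the quadric to $\PP(V)$ multiplies the
restriction to the point $e_s$ by $1-t_s^2$. This accounts for the denominator.

\subsection{Conclusion}
Write $c^{y'}$ for the Pieri coefficient indexed by $y'\in\cP$, and put
$I(y')=\chi_T(\overline M(x,y'),\ev_2^*[\cO_\Omega])$. Every nonempty
$\overline M(x',y')$ has Euler characteristic $1$. So \eqref{QK} reads
$$
I(y')=\sum_{x'\le y'}c^{x'},
$$
where $x'$ has effective degree. By induction on length, $c^{x'}=0$ if
$\ell(x')\le\ell(x)$ and $x'\ne x$, and $c^x=I(x)$. Hence (2) and (5) give
$$
c^y=\sum_R(-1)^{L-|R|}I(y_R)
=(-1)^\delta\sum_K\sum_A(-1)^{|A|}\,
\Theta\bigl([\sigma(K,A)]/(1-H^2)^\epsilon\bigr).
$$
For fixed $K$, the inner sum is computed by applying $1-J_i$ to formal
combinations of states at each free position.

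Interpret an odd block as the doubled block minus the plain one. This agrees
with the definition of $[\sigma]$ and commutes with rectifications. Then
$(1-J_i)\sigma$ equals $\sigma-(\sigma\leftarrow i)$ in cases (I1) and (I2). It
equals the twisted state if $\{c\}$ is doubled or odd, and it is zero
otherwise. Combining the two terms at the last free position, we find that each
run contributes $(-1)^m\Delta$. This proves Theorem \ref{formula}. \qed

\section{Proof of Theorems \ref{positive} and \ref{ordinary}.}\label{proof2}

Say that $f(H)$ is \emph{positive of size $j$} if
$(-1)^{j-1-r}\Theta(f)\in\Rp$. If so, and $t$ is a good ratio, then $tf$ is
positive of size $j$, while $-f$ and $(1-t)f$ are positive of size $j\pm1$. We
must show that $f=\Delta/(1-H^2)^\epsilon$ is positive of size
$$
k+m+\epsilon=|S'|-\kappa(\sigma')+\epsilon .
$$
Note that $\Theta(g\br U)$ depends only on the values $g(t_s)$ for
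$s\in U\setminus[r]$.

\subsection{Cells}
A \emph{cell} is a polynomial $H_b\br U$ with $b\in U$.

\begin{lemma}\label{cell}
Let $A=[r]\setminus U$ and $U\setminus[r]=\{s_1>\dots>s_l\}$. Then
$$
(-1)^{|U|-1-r}\,\Theta(H_b\br U)=\sum_{J\subset A,\ |J|=l-1}\
\frac{t_{s_1}\cdots t_{s_l}}{t_b\prod_{a\in J}t_a}
\prod_{a\in A\setminus J}\Bigl(\frac{t_{s(a)}}{t_a}-1\Bigr),
$$
where $s(a)=s_{1+\#\{a'\in J:\,a'>a\}}$. The cell is positive of size $|U|$,
except possibly in type $D$ when $r=n$, $n+1\in U$, $n\notin U\setminus b$ and
$|D(U)|<2$.
\end{lemma}

\begin{proof}
For $l=0$ both sides vanish. Otherwise the left side is
$t_{s_1}\cdots t_{s_l}/t_b$ times the divided difference of
$\prod_{a\in A}(H_a-1)$ at $t_{s_1},\dots,t_{s_l}$. The formula is the Leibniz
rule.

Cancel $t_b$ if $b>r$. The first fraction is then a product of ratios $t_s/t_a$
with $a\le r<s$, matched in any way. Only the pair $(n,n+1)$ in type $D$ can
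fail to be good, and it can occur only if $r=n$, $n+1\in U$ and
$n\notin U\setminus b$. Suppose this holds and $|D(U)|\ge2$. Then $l\ge2$, so
$s(n)=s_1\ne n+1$ if $n\in A$. Also either $b=n$ or $l\ge3$. So the fraction
consists of at least two ratios, and the matching can avoid $(n,n+1)$.
\end{proof}

\subsection{Nonlinear runs}
Let $D=D(S)$. If $D\ne\emptyset$ there are at least two blocks, so
$\kappa\le|D|-1$. If $o\in S$, at least two blocks are plain. Hence in all cases
$\kappa+\mu+\omega\le|D\setminus o|$.

Assign distinct indices $i\in D\setminus o$ to the factors of $\Gamma$, and
substitute
\begin{align*}
1-H^2&=(1-H_i)+(1-H_{\bar\imath})-(1-H_i)(1-H_{\bar\imath}),\\
H&=t_{\bar\imath}-t_{\bar\imath}(1-H_{\bar\imath})\qquad\text{(in type $B$)}.
\end{align*}
The second formula is used in the factors $H$ and $1+H$. In the fourth and
fifth rows of \eqref{table} one factor $1-H^2$ is missing. Use its index to
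write $H^2=H_i-H_i(1-H_{\bar\imath})$. In the last row keep one factor $H$ as
$H_o$.

A factor $1-H_j$ deletes $j$ from the set inside $\br{\ }$. The indices
$a,\bar a,b,o$ displayed in the table are not assigned to any factor. So
$\Delta$ becomes a combination of cells, with one extra sign for each extra
deletion. By Lemma \ref{cell} it is positive of the required size when
$\epsilon=0$.

If $\epsilon=1$, the cuts $0$ and $n'$ always lie in one block. Since
$D\ne\emptyset$, this forces $\kappa\ge1$ for both $\sigma$ and $\sigma'$. So a
factor $1-H^2$ can be cancelled before the substitution. In type $D$ at most
$\kappa-1\le|D|-2$ indices are then assigned. Every cell has $|D(U)|\ge2$, and
Lemma \ref{cell} applies again.

\subsection{Linear runs}\label{lin}
Here $r\ge n'$. For distinct $s,s'>n'$ the character $t=t_st_{s'}$ is a good
ratio, and
\begin{equation}\label{pair}
(1-H_{\bar s})(1-H_{\bar s'})=t(1-H_s)(1-H_{s'})+(1-t)(1-H^2).
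\end{equation}
There are three cases.

\emph{Case 1: $S'=S\sqcup\{b\}$.} Then $S'$ is isotropic and
$f=H_b\br{S'}/(1-H^2)$. If $S'\subset[r]$, then $\Theta(f)=0$. If
$S'\setminus[r]=\{s\}$, then
$$
\Theta(f)=\frac{t_s}{t_b}\prod_{a\in[r]\setminus S',\ a\ne\bar s}
\Bigl(1-\frac{t_s}{t_a}\Bigr),
$$
which has the required sign. Otherwise choose $s,s'\in S'\setminus[r]$, both
different from $b$ if that set has more than two elements. By \eqref{pair},
$$
f=tf_1+(1-t)H_b\br{S'\cup\{\bar s,\bar s'\}},
$$
where $f_1$ is obtained by replacing $s,s'$ with $\bar s,\bar s'$ in $S'$.
Induction finishes this case.

\emph{Case 2: $S'=S\sqcup\{o,\bar a\}$.} Then
$f=\br{S'}(H_o+H_{\bar a})/(1+H)$. If $s\in S\setminus a$ and $s>r$, the
identity $1-H_{\bar s}=t_s(1-H_s)+(1-t_s)(1+H)$ gives
$$
f=t_sf_1+(1-t_s)(H_o+H_{\bar a})\br{S'\cup\bar s},
$$
where $s$ is replaced by $\bar s$ in $f_1$. So we may assume that
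$S\setminus a\subset[r]$. Only $s=\max(a,\bar a)$ can then contribute to
$\Theta$. Hence $\Theta(f)$ equals $\Theta(H_s\br{S'})$ if $s=\bar a$, and $t_s$
times this if $s=a$.

\emph{Case 3: $S=S^\circ\sqcup\{a,\bar b\}$ and $S'=S\sqcup\{\bar a,b\}$.} Then
\begin{equation}\label{spinor}
f=f(S,S')=\br{S'}-\frac{\br S}{1-H^2}
=H_{\bar a}\br{S'}+\frac{H_b\br{S^\circ\cup\{a,b\}}}{1-H^2}.
\end{equation}
Write $D(S')=\{i,j\}$, and let $b'$ be the element of $\{j,\bar\jmath\}$ outside
$S$. Suppose $s\in S^\circ$ and $s>r$. Put $t=t_st_{\bar\imath}$ and
$U=S'\cup\bar s$. Let $f_1$ be obtained by applying the permutation
$(s\ i)(\bar s\ \bar\imath)$ to $S$ and $S'$. From $H_{\bar s}=tH_{\bar\imath}$
and \eqref{pair} we get
\begin{equation}\label{reduce}
f=\begin{cases}
tf_1+(1-t)H_{b'}\br U,&\bar\imath\in S,\\
f_1+(1-t)H_{\bar\imath}\br U,&i\in S.
\end{cases}
\end{equation}
This step preserves $|S|$ and the parity of $|S\setminus[n]|$. Repeating it, we
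may assume that $S^\circ\subset[r]$.

If $S$ contains exactly one of $i,j$, say $i$, then \eqref{spinor} gives
$\Theta(f)=\Theta(H_{\bar\imath}\br{S'})$. If it contains neither, then
\eqref{pair} gives $f=t_{\bar\imath}t_{\bar\jmath}f(S^\circ\cup\{i,j\},S')$.

It remains to treat $i,j\in S$, where $\Theta(f)=\Theta(\br{S'})$. If at most
one of $\bar\imath,\bar\jmath$ exceeds $r$, this equals $\Theta(H_s\br{S'})$
with $s=\max(\bar\imath,\bar\jmath)$. Suppose both do, and that there is an
$a'\in[r]\setminus S'$. At the points $H=t_{\bar\imath}$ and
$H=t_{\bar\jmath}$ we have
$$
\br{S'}=(1-t_{\bar\imath}/t_{a'})\,H_{\bar\imath}\br{S'\cup a'}
+H_{\bar\jmath}\br{(S'\cup a')\setminus\bar\imath}.
$$
If there is no such $a'$, then $S=[r]$ and the run is bad. None of the cells
produced in the three cases is an exception in Lemma \ref{cell}.

\subsection{Bad runs}
A bad run ends in Case 3, and all its sets before the last step are isotropic.
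Since $k=n-p<n$, it has made an earlier insertion. Let its \emph{partner} be
obtained by changing the last such insertion into a skip.

From there on, the partner's set is the maximal isotropic set of the bad run
with one element $g$ removed. At each later free position the bad run is not
abandoned, so its set contains both $a$ and $\bar b$. For the partner, (I2)
applies if $g\notin\{a,\bar b\}$, and (I1) applies otherwise. So the partner is
a run, and it is not bad.

Suppose two bad runs have the same partner. Their changed insertions are at
different positions. Just after the later of these, their two sets are maximal
isotropic, have the same parity, and contain the partner's set of size $n-1$.
Hence they are equal. But then the run which inserted earlier already contained
the end of an arrow at that position. Its set could not contain both $a$ and
$\bar b$, a contradiction. So the map is injective.

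The weights of the two runs carry opposite signs $(-1)^{m-p}$. We must
therefore consider $f-f_-$, where $f_-$ belongs to the partner. If
$g\in\{a,\bar b\}$, we may assume $g=\bar b$. Then \eqref{spinor} gives
$f-f_-=H_{\bar a}\br{S'}$, which is a cell.

If $g\in S^\circ$, then $f-f_-=H_gf$. Apply \eqref{reduce} as before, treating
$g$ last if $g>r$. In each added term write $H_g=1-(1-H_g)$. This gives two
cells, each with $|D|\ge2$ and the correct sign. The parity is even, so the
remaining term is a product of good ratios times $\Theta(H_g\br{S'})$, where the
reduced set $S'$ still contains $g$. Theorem \ref{positive} follows. \qed

\subsection{Forgetting the torus}
Set all $t_a=1$ and $H=1+h$. For a nonlinear run, \eqref{table} gives
$$
f=H(1-H)^{N-k-m-\epsilon}Z(h).
$$
The number $\chi(\PP(F),H(1-H)^j)$ is $1$ for $j=N-r-1$ and $0$ for other
$j\ge0$. So the weight is the coefficient of $h^{m-p}$ in $Z$.

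In particular, a cell $H_b\br U$ contributes $1$ if $|U|=r+1$, and $0$
otherwise. In Cases 2 and 3 of Section \ref{lin}, a run which is not bad
therefore has weight $1$ if $m=p$, and $0$ otherwise. In Case 1 the weight is
$1$ if $|S'|=r$ and $|S'\setminus[r]|$ is odd, and $0$ otherwise. Here $|S'|=r$
is equivalent to $m=p$, and it forces $r=n$.

For a bad run together with its partner, the only surviving cell has
$|U|=n+2$ and contributes $0$. This proves Theorem \ref{ordinary}. \qed

\section{Examples}\label{examples}

We write a state as $(S;\text{blocks})$ and underline doubled blocks.

\subsection{A double cover}
Let $X=G/B$ in type $B_2$, with $S_0=\{1,2\}$ and $r=4$. Then $\epsilon=1$ and
$p=2$. Take $u=s_1$, $w=s_1s_2s_1s_2$, $d=0$ and $Q=1212$, so that $\delta=3$.

The path $K=\{3\}$ has free positions $4,2,1$ and two runs. The first is
$$
(12;0123)\to(1234;013|2)\to(1235;03|12)\to(12345;03|\underline1|2),
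$$
followed by a twist. It has $\Delta=H(1-H^2)$ and weight
$t_5=e^{-\alpha_1-\alpha_2}$. The second skips position $4$ and then inserts
twice. It has $\Delta=H_5(1-H^2)$ and weight $1$.

The path $K=\{1\}$ has free positions $4,2$ and one run. This run is linear,
with $S'=\{1,2,3,5\}$, and has weight $t_5/t_4-1$. Thus
$$
-c_u^{w,0}=e^{-\alpha_1-\alpha_2}+1+(e^{-\alpha_1}-1).
$$

\subsection{A quantum coefficient}
Let $X$ be the quadric of type $B_2$, with $S_0=\{1\}$ and $r=p=1$. Take
$u=s_2s_1$, $w=s_1$ and $d=1$. Then $\delta=2$, and we may use $Q_0=102102$.

The only path omits the first two letters of $Q$, and it reaches them with
$S=\{4\}$. Inserting both letters gives weight $0$. Skipping $0$ and inserting
$1$ gives the cell $H_5\br{\{4,5\}}$, of weight $t_4/t_1$. Hence
$c_u^{w,1}=-e^{-\theta}$.

\subsection{A bad run}
Let $X$ be the quadric of type $D_3$, with $S_0=\{1\}$, $r=3$ and $p=2$. Take
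$u=\mathrm{id}$, $d=0$ and $Q=321$. There are two runs. The run
$1\to12\to123\to12345$ is bad and has weight $-1$. Its partner
$1\to12\to12\to124$ has weight $1$. The coefficient is $0$, as it must be
because $\cO^{\mathrm{id}}=1$.

\end{document}
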